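# Kähler groups acting on two-dimensional complexes

Claude

*Autonomous unpublished manuscript*

**Introduction.**

A group is called Kähler when it is the fundamental group of a compact Kähler manifold $X$. M. Gromov and R. Schoen ([GS]) proved that every nonelementary action of such a group on a tree comes from a holomorphic map of $X$ onto a Riemann surface. Much less is known about actions on complexes of dimension two. In particular it is an open problem whether a Kähler group of cohomological dimension two must be a surface group (the preprint [BM2] studies this under a hypothesis of holomorphic convexity).

The answer is positive for one-relator groups ([BM1]), groups of deficiency at least two ([Ko]), small cancellation groups ([DG]) and cubulated groups ([DP]). The arguments behind these results do not reach groups with Kazhdan's property (T). Harmonic maps do, when the complex is covered by totally geodesic planes, as Euclidean buildings ([GS], [BDM]) and hyperbolic buildings ([DMV]) are. A negatively curved polygonal complex need contain no such plane, and many hyperbolic Kazhdan groups act properly and cocompactly on complexes of this kind ([BS], [CCKW]).

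The purpose of this note is to extend the Gromov–Schoen theorem to these complexes. We say that a simply connected 2-complex $K$ is *combinatorially hyperbolic* in either of two cases:

- $K$ is a polygonal complex whose faces have at least $p$ sides and whose vertex links have girth at least $q$, with $1/p+1/q<1/2$.
- $K$ is a complex of triangles whose vertices have three types, one of each type in every triangle, and the links of type $i$ have girth at least $2m_i$, with $1/m_0+1/m_1+1/m_2<1$. The development of a triangle of groups with angle sum less than $\pi$ is of this form ([St]). Actions are here required to preserve types.

**Theorem** (5.3). *Let $X$ be a compact Kähler manifold, and let $\pi_1X$ act nonelementarily on a combinatorially hyperbolic complex $K$. Then $X$ fibres over a hyperbolic orbifold Riemann surface $C$, and on some nonempty invariant convex subset of $K$ the action factors through $\pi_1^{orb}C$.*

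The complex is not assumed to be locally finite, nor the action to be proper or cocompact. It follows that an infinite Kähler group acting properly and cocompactly on such a complex is virtually a surface group (5.4).

In §1 we give $K$ a Euclidean metric and embed it equivariantly in a locally infinite Euclidean building $\Delta$, by freely adding the triangles that its links lack. In §2 we recall how a harmonic map to $\Delta$ produces two holomorphic one-forms $\omega_1,\omega_2$ on a ramified cover of $X$. This relies on the regularity theorem of C. Breiner, B. Dees and C. Mese ([BDM]).

Everything then depends on the product $\omega_1\wedge\omega_2$. When it vanishes we obtain a fibration or a very degenerate action (§3). When it does not, we show that the image of the map has no free edges, so that it lies in $K$, and that each of its vertices is surrounded by an angle of exactly $2\pi$ (§4). Negative curvature excludes this. In §5 we collect these results in a theorem which also covers the limiting Euclidean cases (5.1), and give examples.

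The general problem on dimension two is not solved here. Our method needs triangles of the three Euclidean Coxeter shapes, and it gives no obstruction for complexes that are themselves Euclidean buildings.

## §1. Triangle complexes and their completions

We define the complexes that we will study and embed each of them in a Euclidean building. The procedure is modelled on the free construction of generalized polygons by J. Tits ([T1]). Free constructions have been used to produce buildings by several authors, see for instance [BP] and [BK]. We need a version that is equivariant and in which the added triangles can be recognized.

Fix a triple $(n_0,n_1,n_2)$ which is, up to order, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Let $E$ be the Euclidean plane and $T\subset E$ a triangle with angle $\pi/n_i$ at its vertex of type $i$. The reflections in the sides of $T$ generate a group $W_a$, and the images of $T$ under $W_a$ tile $E$. We denote by $\Lambda$ the lattice of translations in $W_a$, and by $W$ the finite group of linear parts.

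**Definition 1.1.** A *triangle complex* is a simply connected complex $K$, not reduced to a point, with the following properties. Its cells are copies of $T$ and of its faces, glued by type-preserving isometries, and the link of every vertex of type $i$ has no cycle with fewer than $2n_i$ edges.

Such a complex is a complete CAT(0) space ([BH], I.7 and II.5), and its links are bipartite graphs. It carries a folding map $\tau\colon K\to T=E/W_a$. All actions on triangle complexes will be by type-preserving automorphisms. Hence a group that fixes a point also fixes a vertex.

**Definition 1.2.** A *wheel* at a vertex $v$ of type $i$ is a set of $2n_i$ triangles that form a cycle in the link of $v$. A *flat set* is a nonempty set $\mathcal T$ of triangles such that, for every $\sigma\in\mathcal T$ and every vertex $v$ of $\sigma$, some wheel at $v$ contains $\sigma$ and is contained in $\mathcal T$.

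For instance, the triangles of an isometrically embedded Euclidean plane form a flat set.

**Proposition 1.3.** *Let a group $G$ act on a triangle complex $K$. There are triangle complexes $K=K_0\subset K_1\subset K_2\subset\cdots$, with compatible actions of $G$, such that:*

*(i) The union $\Delta=\bigcup K_r$ is a Euclidean building modelled on $(E,W_a)$.*

*(ii) Every triangle of $K_{r+1}$ that is not in $K_r$ has an edge lying in no other triangle of $K_{r+1}$.*

*(iii) A subgroup of $G$ that fixes a point of $\Delta$ fixes a vertex of $K$.*

*Proof.* We obtain $K_{r+1}$ from $K_r$ by performing all the following attachments simultaneously.

(a) Along every edge we attach one new triangle, with a new opposite vertex.

(b) Let $v$ be a vertex of type $i$, and put $n=n_i$. Let $\{a,b\}$ be a pair of vertices of the link of $v$ at distance at least $n+1$, possibly infinite. Suppose that $a,b$ have the same type if $n$ is odd, and different types if $n$ is even. We attach a fan of $n-1$ new triangles with apex $v$, whose first and last radial edges are the edges $a$ and $b$. All the other edges of the fan are new.

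The construction involves no choices, so $G$ acts on $K_{r+1}$. Each attached piece is a disc glued along an arc of its boundary, so $K_{r+1}$ is simply connected. Property (ii) holds with a new edge in case (a), and with the edge opposite to $v$ in case (b).

Let us check the links. The link of a new vertex is a path. The link of an old vertex $v$ acquires some pendant edges, which lie in no cycle, and one new path of length $n-1$ for each pair $\{a,b\}$ as in (b). It remains bipartite, so its cycles have even length.

- A cycle containing exactly one new path has length at least $(n-1)+(n+1)=2n$.
- A cycle containing exactly two has length greater than $2(n-1)$, because the two paths join different pairs. So its length is at least $2n$.
- A cycle containing three or more has even length at least $3(n-1)$, which again is at least $2n$.

Thus $K_{r+1}$ is a triangle complex, and so is $\Delta$.

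By (a), all vertices of the links of $\Delta$ have infinite valence. Let $a,b$ be vertices of the link of $v$ whose types are as in (b). At a stage containing both, their distance is at most $n-1$ or at least $n+1$, by parity. In the second case it drops to $n-1$ at the next stage. If the types are not as in (b), we apply this to $a$ and a neighbour of $b$.

So the link has diameter at most $n$ and girth at least $2n$, and it is a generalized $n$-gon. A simply connected complex with such links is a building, by the local characterization of Tits ([T2]; [R], Ch. 4). This proves (i).

Finally, a subgroup fixing a point of $\Delta$ fixes a vertex. If this vertex was added in passing from $K_r$ to $K_{r+1}$, the subgroup preserves the piece that introduced it. It then fixes the attaching edge in case (a) and the apex in case (b), and these lie in $K_r$. Now (iii) follows by induction on $r$. ∎

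The subcomplex $K$ is in general not convex in $\Delta$, and $\Delta$ is full of flat planes. Property (ii) shows, however, that the completion creates no flat set with finitely many orbits.

**Corollary 1.4.** *A $G$-invariant flat set $\mathcal T$ of $\Delta$ that consists of finitely many orbits is contained in $K$.*

*Proof.* There is a least $r$ such that $\mathcal T$ lies in $K_r$. Every edge of a triangle of $\mathcal T$ lies in a second triangle of $\mathcal T$, supplied by a wheel at one of its endpoints. By 1.3 (ii) this forces $r=0$. ∎

## §2. Harmonic maps and holomorphic one-forms

We collect the results on harmonic maps that we will use, and dispose of the actions that fix a point at infinity. We then recall the construction of the spectral cover (cf. [Ka], [E]).

From now on $X$ is a connected compact Kähler manifold of complex dimension $d$. Its fundamental group $G$ acts on a triangle complex $K$, and $\Delta$ is the building of 1.3. Universal covers are denoted by a tilde.

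A *fibration* is a surjective holomorphic map $f\colon X\to C$ with connected fibres onto a compact Riemann surface. Its *fibre group* is the image $N\subset G$ of the fundamental group of a smooth fibre. It is a normal subgroup, and $G/N=\pi_1^{orb}C$ for the orbifold structure given by the multiple fibres (see [P]).

**Definition 2.1.** An isometry is *elliptic* if it fixes a point. A group acting by isometries is *almost elliptic* if it has a subgroup of finite index whose commutator subgroup consists of elliptic elements.

By 1.3 (iii), these notions are the same for $K$ and for $\Delta$.

**Theorem 2.2** ([GS], §9; see [Su], [P] for trees that are not locally finite). *Let the fundamental group of a compact Kähler manifold $M$ act on a simplicial tree. Then either a subgroup of index at most two fixes a point or an end of the tree, or $M$ has a fibration whose fibre group fixes a point.*

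In the first case the group is almost elliptic on the tree. Indeed, the signed translation length towards a fixed end is a homomorphism to $\mathbb R$ whose kernel consists of elliptic elements.

**Lemma 2.3.** *If $G$ fixes a point of $\Delta\cup\partial\Delta$, then $G$ or the fibre group of some fibration of $X$ is almost elliptic.*

*Proof.* This is clear if the point is in $\Delta$. Otherwise, as types are preserved, $G$ fixes a vertex $\xi$ of the spherical building $\partial\Delta$. Call two rays towards $\xi$ equivalent when they share a subray. The classes form a simplicial tree, the panel tree of $\xi$ ([R], Ch. 10), on which $G$ acts.

Let $\beta\colon G\to\mathbb R$ be the homomorphism that measures the change in a Busemann function at $\xi$. An element $g$ that fixes a point of the panel tree shifts some ray along itself by $\beta(g)$. If $g$ is moreover a product of commutators, then $\beta(g)=0$ and $g$ is elliptic on $\Delta$. So a subgroup that is almost elliptic on the tree is almost elliptic on $\Delta$, and 2.2 concludes the proof. ∎

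Suppose now that $G$ fixes no point of $\Delta\cup\partial\Delta$. Since $\Delta$ has finite dimension, the displacement function of a finite generating set of $G$ has bounded sublevel sets ([CL], Prop. 1.8). By [KS], Thm. 2.1.3, there is then an equivariant Lipschitz harmonic map
$$u\colon\tilde X\longrightarrow\Delta ,$$
and it is not constant. We keep this hypothesis and this map until the end of §4.

**Theorem 2.4** ([BDM]; [GS] for locally finite buildings). *There is a closed set $S\subset X$, of Hausdorff codimension at least two, such that every point of $\tilde X$ over $X\setminus S$ has a neighbourhood that $u$ maps pluriharmonically into an apartment.*

On such a neighbourhood $u=\iota\circ x$, where $\iota\colon E\to\Delta$ is a type-preserving isometric embedding and $x$ is an $E$-valued pluriharmonic function. We call $x$ a *branch* of $u$. Two branches $x,x'$ on a connected open set have the same image in $E/W_a$. By Baire's theorem and analyticity, $x'=wx$ for some $w\in W_a$.

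**Proposition 2.5.** *There are*

- *a finite Galois cover $\Sigma\to X$, with $\Sigma$ normal and irreducible,*
- *a resolution $Y\to\Sigma$, with $Y$ compact Kähler,*
- *a nonzero holomorphic one-form $\omega$ on $Y$ with values in $E\otimes\mathbb C$,*

*with the following properties, where $\tilde u\colon\tilde Y\to\Delta$ is the map induced by $u$.*

*(i) On an open set $Y_0$, whose complement has Hausdorff codimension at least two, we have locally $\operatorname{Re}\omega=dx$ for a branch $x$.*

*(ii) The form $\omega$ vanishes along the fibres of $Y\to\Sigma$, and the Galois group transforms it by elements of $W$.*

*(iii) For every piecewise $C^1$ path $\gamma$ from $y$ to $y'$ in $\tilde Y$, we have $\operatorname{dist}(\tilde u(y),\tilde u(y'))\le\int_\gamma|\operatorname{Re}\omega|$.*

*(iv) The periods of $\operatorname{Re}\omega$ lie in $\frac12\Lambda$. They lie in $\Lambda$ if $\operatorname{Re}\omega$ has rank two at some point.*

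*Proof.* Let $\mathcal V=\Omega^1_X\otimes_{\mathbb R}E$. On $X\setminus S$ the unordered family of local holomorphic sections $2\,\partial(wx)$, $w\in W$, of $\mathcal V$ does not depend on the branch $x$. It is bounded because $u$ is Lipschitz. So the coefficients of
$$P(t,\lambda)=\prod_{w\in W}\bigl(t-\langle\lambda,2\,\partial(wx)\rangle\bigr),\qquad \lambda\in\mathcal V^*,$$
are bounded holomorphic tensors on $X\setminus S$. They extend to $X$, as $S$ has zero $(2d-1)$-dimensional measure ([Ch], A1.4).

The vectors $e\in\mathcal V$ with $P(\langle\lambda,e\rangle,\lambda)=0$ for all $\lambda$ form an analytic set that is finite over $X$. Its fibres over $X\setminus S$ are $W$-orbits. Let $\Sigma$ be the normalization of a component that dominates $X$. Then $X$ is the quotient of $\Sigma$ by the stabilizer of this component in $W$.

Let $Y\to\Sigma$ be a projective resolution. The manifold $Y$ is Kähler, being projective over $X$. Let $\omega$ be the pullback of the tautological form on $\mathcal V$. Then (ii) holds. Property (i) holds over the complement of $S$ and of a proper analytic subset outside which $Y\to X$ is étale.

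Inequality (iii) follows from (i) for paths over $Y_0$. Any path can be approximated by such paths, so it holds in general.

In the same way, any loop in $Y$ can be moved into $Y_0$. If $\ell$ is its period, continuation along the loop takes a branch $x$ to $x+\ell$. So $x+\ell=wx$ for some $w\in W_a$. The linear part of $w$ fixes the span of the values of $\operatorname{Re}\omega$, which is nonzero and contains $\ell$. If this linear part is trivial, as it must be in rank two, then $\ell\in\Lambda$. Otherwise it is a reflection, and $w^2$ is the translation by $2\ell$. ∎

The image of $\pi_1Y$ has finite index in $G$, and $\tilde u(\tilde Y)=u(\tilde X)$. We choose orthonormal coordinates on $E$ and write $\omega=(\omega_1,\omega_2)$.

## §3. The case $\omega_1\wedge\omega_2=0$

In this case the forms define a foliation of codimension one. The Castelnuovo–De Franchis theorem and Theorem 2.2 either turn it into a fibration or show that the action is degenerate.

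**Lemma 3.1.** *If $\omega$ is pulled back by a fibration $h\colon Y\to C'$, then $X$ has a fibration whose fibre group fixes a point of $\Delta$.*

*Proof.* By 2.5 (ii), $h$ is constant on the fibres of $Y\to\Sigma$, so it is defined on $\Sigma$. Its general fibres are the leaves of $\ker\omega$, and the Galois group $\Gamma$ permutes them. So $\Gamma$ acts on $C'$, and we get a fibration $f\colon X=\Sigma/\Gamma\to C'/\Gamma$.

Let $F'\subset Y$ be a general fibre of $h$. It maps onto a smooth fibre $F$ of $f$, and the image of $\pi_1F'$ has finite index in $\pi_1F$. By 2.5 (iii), $\tilde u$ is constant on each component of the preimage of $F'$, so $\pi_1F'$ fixes a point of $\Delta$. Thus $\pi_1F$ has a finite orbit, and it fixes the circumcentre of this orbit. ∎

**Proposition 3.2.** *If $\omega_1\wedge\omega_2=0$, then either $G$ is almost elliptic, or $X$ has a fibration whose fibre group fixes a point.*

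*Proof.* If $\omega_1,\omega_2$ are linearly independent, they are pulled back by a fibration of $Y$, by the Castelnuovo–De Franchis theorem (see [Ca]). Then 3.1 applies. Otherwise we may assume that $\omega_1\ne0$ and $\omega_2=c\,\omega_1$ with $c\in\mathbb C$.

Suppose that $c$ is not real. Then $z\mapsto(\operatorname{Re}z,\operatorname{Re}cz)$ is an $\mathbb R$-linear isomorphism $\mathbb C\to E$. By 2.5 (iv) the periods of $\omega_1$ lie in a lattice of $\mathbb C$. So $\omega$ is pulled back by a map to an elliptic curve, and we apply 3.1 to the Stein factorization of this map.

Suppose that $c$ is real. By 2.5 (iv) the periods of $\operatorname{Re}\omega_1$ form a discrete group, which is nonzero because $Y$ is compact Kähler. So a primitive $\varphi\colon\tilde Y\to\mathbb R$ descends to a real analytic map from $Y$ to a circle. This map has finitely many critical values and is a fibre bundle between them, and its fibres are finite polyhedra.

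The space $R$ of connected components of the level sets of $\varphi$ is therefore a graph on which $\pi_1Y$ acts. It is a tree because $\tilde Y$ is simply connected. The components are connected by piecewise $C^1$ paths. So by 2.5 (iii), $\tilde u$ factors through an equivariant map $R\to\Delta$.

We apply 2.2 to $Y$ and $R$. In its first case $\pi_1Y$ is almost elliptic on $R$, hence on $\Delta$, and then so is $G$. In its second case there is a fibration $h$ of $Y$ whose fibre group fixes a point of $R$. This group preserves $\varphi$, so $\operatorname{Re}\omega_1$ has no periods on the smooth fibres of $h$. Hence $\omega_1$ vanishes on them and is pulled back by $h$, and 3.1 applies. ∎

## §4. The case $\omega_1\wedge\omega_2\neq0$

Here we prove that the image of $u$ determines a flat set with finitely many orbits. The point that needs care is that a triangle of the image might approach one of its vertices only along the zeros of $\omega_1\wedge\omega_2$. We exclude this with a Monge–Ampère measure.

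Let $D\subset Y$ be the zero set of $\omega_1\wedge\omega_2$, a proper analytic subset. Outside $D$ the form $\operatorname{Re}\omega$ has rank two. By 2.5, a branch continues to a pluriharmonic map $x\colon\tilde Y\to E$. It descends to a real analytic map
$$\bar x\colon Y\to E/\Lambda ,$$
which is a submersion outside $D$. Writing $\tau$ also for the projection $E\to E/W_a$, we have
$$\tau\circ\tilde u=\tau\circ x. \tag{4.1}$$
This holds over $Y_0$, hence everywhere by continuity.

**Lemma 4.2.** *Let $y\in\tilde Y$ be a point that does not lie over $D$, and such that $x(y)$ is a vertex of the tiling. Then there is a neighbourhood $U$ of $y$ on which $\tilde u=\iota\circ x$, where $\iota$ maps the sectors around $x(y)$ bijectively to the corners of a wheel at $\tilde u(y)$.*

*Proof.* Choose $U$ so that $x|_U$ is a submersion with connected fibres onto a small disc centred at $x(y)$. By 2.5 (iii), $\tilde u=\iota\circ x$ on $U$ for a continuous map $\iota$, and $\tau\circ\iota=\tau$ by (4.1).

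Hence $\iota$ sends the centre to a vertex of the same type $i$. It sends each of the $2n_i$ open sectors into an open triangle at that vertex, and each radius between two sectors into an open edge. This defines a closed walk of length $2n_i$ in the link.

Suppose that two adjacent sectors went to the same triangle. Then $\iota$ would identify points that are symmetric about their common radius. The preimage of this radius in $U$ is a real hypersurface, so by 2.5 (i) it contains a point over $Y_0$. Near that point $\tilde u$ is the composite of $x$ with an embedding, which is a contradiction.

So the walk does not backtrack. As the link has girth $2n_i$, the walk is an embedded cycle. ∎

Every closed tile embeds in the torus $E/\Lambda$.

**Lemma 4.3.** *Let $t$ be an open tile of $E/\Lambda$, let $v$ be one of its vertices, and let $Q$ be a connected component of $\bar x^{-1}(t)$. Then $\overline Q\cap\bar x^{-1}(v)$ is not contained in $D$.*

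*Proof.* Let $\kappa$ be a Kähler form on $Y$, and let $x_1,x_2$ be the local coordinate functions of $\bar x$. The form
$$\theta=(i\,\partial x_1\wedge\bar\partial x_1)\wedge(i\,\partial x_2\wedge\bar\partial x_2)\wedge\kappa^{d-2}$$
is globally defined, nonnegative, and positive outside $D$. We can write $\theta=dx_1\wedge dx_2\wedge\eta$, where $\eta$ is a constant multiple of the closed form $\operatorname{Im}\omega_1\wedge\operatorname{Im}\omega_2\wedge\kappa^{d-2}$.

The map $Q\to t$ is proper. By Stokes' theorem, $\int_Q\bar x^*(d\alpha)\wedge\eta=0$ for every compactly supported one-form $\alpha$ on $t$. So the direct image of the measure $\theta|_Q$ is a constant multiple $m$ of the area measure of $t$. Since $Q$ is open and nonempty, $m>0$.

Take coordinates centred at $v$ on a small disc $B\subset E/\Lambda$. Let $g\ge0$ be an even smooth function on $\mathbb R$ with compact support, with $g(0)>0$ and $\int g=1$. Put $g_r(s)=g(s/r)/r$, and let $\psi_r$ be the convolution of $g_r$ with $|s|/2$. Then $\psi_r$ is convex, $\psi_r''=g_r$, and $\psi_r\to|s|/2$ uniformly as $r\to0$. On $\bar x^{-1}(B)$ consider the measures
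$$\mu_r=g_r(x_1)\,g_r(x_2)\,\theta=i\partial\bar\partial\psi_r(x_1)\wedge i\partial\bar\partial\psi_r(x_2)\wedge\kappa^{d-2}.$$
Near $v$ the tile $t$ is a cone. So for small $r$ the number $\mu_r(Q)$ is a constant $m_0>0$, namely $m$ times the integral of $g(s_1)g(s_2)$ over that cone.

The functions $\psi_r(x_j)$ are plurisubharmonic and converge uniformly. By [BT], the $\mu_r$ converge weakly to
$$\mu=\tfrac14\, i\partial\bar\partial|x_1|\wedge i\partial\bar\partial|x_2|\wedge\kappa^{d-2},$$
and this measure gives no mass to pluripolar sets. In particular $\mu(D)=0$.

The supports of the $\mu_r$ shrink to the compact set $\bar x^{-1}(v)$, and $\overline Q$ is closed. Therefore
$$\mu\bigl(\overline Q\cap\bar x^{-1}(v)\bigr)\ \ge\ \limsup_{r\to0}\mu_r(\overline Q)\ \ge\ m_0>0 ,$$
and this set cannot lie in $D$. ∎

**Proposition 4.4.** *If $\omega_1\wedge\omega_2\ne0$, then $K$ contains a $G$-invariant flat set with finitely many orbits and connected union.*

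*Proof.* Let $\mathcal T$ be the set of triangles of $\Delta$ whose interior meets $u(\tilde X)$. It is $G$-invariant. The preimage under $x$ of the union of the open tiles is dense in $\tilde Y$. So by (4.1), the union of the closed triangles of $\mathcal T$ contains the connected set $u(\tilde X)$. Since each of these triangles meets $u(\tilde X)$, the union is nonempty and connected.

Let $\sigma\in\mathcal T$. By (4.1), a component $\tilde Q$ of the preimage under $\tilde u$ of the interior of $\sigma$ is a component of the preimage under $x$ of an open tile. So it covers a component $Q$ of $\bar x^{-1}(t)$, for an open tile $t$ of $E/\Lambda$, and $Q$ determines the orbit of $\sigma$.

There are finitely many tiles $t$. Each $\bar x^{-1}(t)$ has finitely many components, being a semianalytic subset of a compact manifold. Hence $\mathcal T$ has finitely many orbits.

Now fix a vertex of $\sigma$, and let $v$ be the vertex of $t$ of the same type. By 4.3 there is a point of $\overline Q\setminus D$ over $v$. Near it, $\bar x^{-1}(t)$ is the preimage of a single sector under a submersion, so it is connected and contained in $Q$. The point therefore has a lift $y$ in the closure of $\tilde Q$.

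Then $\tilde u(y)$ is the chosen vertex of $\sigma$. The wheel given by 4.2 contains $\sigma$ and is contained in $\mathcal T$. Thus $\mathcal T$ is a flat set, and by 1.4 it lies in $K$. ∎

## §5. Actions of Kähler groups

We now state the general result, which involves no hyperbolicity. From it we derive the theorem of the introduction and its consequences for proper actions.

**Theorem 5.1.** *Let $X$ be a compact Kähler manifold, and let $G=\pi_1X$ act on a triangle complex $K$. At least one of the following holds:*

*(i) $K$ contains a $G$-invariant flat set with finitely many orbits and connected union.*

*(ii) $G$ is almost elliptic.*

*(iii) $X$ has a fibration whose fibre group is almost elliptic.*

*Proof.* If $G$ fixes a point of $\Delta\cup\partial\Delta$ we apply 2.3. Otherwise we have the forms $\omega_1,\omega_2$ of 2.5. We apply 3.2 if their product vanishes and 4.4 if it does not. By 1.3 (iii), the conclusions about elliptic elements pass from $\Delta$ to $K$. ∎

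Case (i) cannot be omitted. The group of a product of two Riemann surfaces of genus at least two acts on a product of two trees, through free quotients of its factors, and this action satisfies neither (ii) nor (iii).

An action on a Gromov hyperbolic space is *nonelementary* if there are two loxodromic elements with no common fixed point at infinity. We use two standard facts ([G], §8):

- A nonelementary group contains a free subgroup of rank two whose nontrivial elements are loxodromic. In particular it is not almost elliptic.
- An elementary group with unbounded orbits has a canonically associated set of one or two boundary points.

**Proposition 5.2.** *Let $K$ be a Gromov hyperbolic triangle complex without flat sets, and let $G=\pi_1X$ act nonelementarily on it. Then $X$ has a fibration $X\to C$ whose fibre group $N$ fixes a vertex of $K$, and the orbifold $C$ is hyperbolic.*

*Proof.* Cases (i) and (ii) of 5.1 are excluded, so some fibre group $N$ is almost elliptic, hence elementary. If its orbits were unbounded, its canonical set of one or two boundary points would be preserved by its normalizer $G$. This is impossible. So $N$ has bounded orbits and fixes a point of the complete CAT(0) space $K$.

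The fixed set of $N$ is convex and $G$-invariant, and $G/N=\pi_1^{orb}C$ acts nonelementarily on it. So this group is not virtually abelian, and $C$ is hyperbolic. ∎

**Theorem 5.3.** *Let $X$ be a compact Kähler manifold, and let $\pi_1X$ act nonelementarily on a combinatorially hyperbolic complex $K$. Then $X$ fibres over a hyperbolic orbifold Riemann surface $C$, and on some nonempty invariant convex subset of $K$ the action factors through $\pi_1^{orb}C$.*

*Proof.* The polygonal case reduces to the other one by barycentric subdivision. The three types are then vertices, midpoints of edges and centres of faces, and $(m_0,m_1,m_2)=(q,2,p)$.

Order the types so that $m_0\le m_1\le m_2$, and set
$$(n_0,n_1,n_2)=\begin{cases}(3,3,3)&\text{if } m_0\ge3,\\ (2,4,4)&\text{if } m_0=2,\ m_1\ge4,\\ (2,3,6)&\text{if } m_0=2,\ m_1=3.\end{cases}$$
Then $n_i\le m_i$ for all $i$, so $K$ is a triangle complex. The inequality is strict for some $i$, because $\sum1/m_i<\sum1/n_i$. There are no wheels at the vertices of that type, and so $K$ has no flat sets.

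Giving the triangles the hyperbolic metric with angles $\pi/m_i$ makes $K$ a CAT($-1$) space, and this is a bilipschitz change of metric. So $K$ is Gromov hyperbolic and 5.2 applies. The fixed set of the fibre group is convex for either metric. ∎

**Corollary 5.4.** *Let $\Gamma$ act properly and cocompactly on a triangle complex without flat sets, for instance on a combinatorially hyperbolic complex. Then every infinite Kähler subgroup of $\Gamma$ is an extension of a cocompact Fuchsian group by a finite kernel. If it is torsion free, it is the fundamental group of a compact Riemann surface of genus at least two.*

*Proof.* The complex contains no Euclidean plane, so it is Gromov hyperbolic ([BH], III.H.1.5), and $\Gamma$ is a hyperbolic group. An infinite Kähler group is not virtually cyclic, since its subgroups of finite index have even first Betti number. So an infinite Kähler subgroup of $\Gamma$ acts nonelementarily.

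The fibre group of 5.2 fixes a vertex, hence is finite. A torsion free group is then equal to $\pi_1^{orb}C$, and $C$ has no orbifold points. ∎

**Corollary 5.5.** *Let $G$ be a Kähler group all of whose subgroups of finite index have finite abelianization, for instance a Kähler group with property (T). Then every action of $G$ on a triangle complex without flat sets fixes a vertex.*

*Proof.* For every fibration the quotient $\pi_1^{orb}C$ is finite, as otherwise it would have a subgroup of finite index with infinite abelianization. So $G$ is almost elliptic by 5.1. By the hypothesis, the commutator subgroup in Definition 2.1 has finite index in $G$. In particular it is finitely generated.

S. Norin, D. Osajda and P. Przytycki have proved that a finitely generated group of elliptic automorphisms of a CAT(0) 2-complex, with finitely many shapes and with angles that are rational multiples of $\pi$, has a fixed point ([NOP]). So $G$ has a finite orbit, and it fixes a point. ∎

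**Examples 5.6.**

(i) Let $\Gamma$ act properly and cocompactly on a simply connected 2-dimensional simplicial complex whose links have girth at least 7. Such groups have property (T) when the links are sufficiently good expanders ([BS]). By 5.4, no infinite Kazhdan group of this kind is Kähler.

(ii) The fundamental group of a triangle of finite groups with angle sum less than $\pi$ can be Kähler only if it is finite or virtually a surface group. This applies to the hyperbolic Kazhdan groups of this form constructed in [CCKW], to their subgroups of finite index, and to their extensions by finite kernels, which act on the same complex.

(iii) An Artin group all of whose finite labels are at least 4 acts on its Deligne complex ([CD]). This is a combinatorially hyperbolic complex, with $(m_0,m_1,m_2)=(3,2,8)$, and it is not locally finite. By 5.3, every homomorphism from a Kähler group $\pi_1X$ to this Artin group whose image acts nonelementarily forces $X$ to fibre over a hyperbolic orbifold.
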